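\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\calO{\mathcal{O}}
\newcommand\calG{\mathcal{G}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Rigidity and Uniform Bounds]{Rigidity and Uniform Bounds for the Factorization of Iterated Quadratic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 37P15, 11R09, 11J87}

\begin{abstract}
We show that the number of irreducible factors of an iterate of an irreducible quadratic $f\in\Z[x]$ is bounded by an absolute constant. The proof rests on a rigidity theorem for arboreal Galois representations, valid over the $S$-integers of any number field. For every closed group $H$ of automorphisms of the binary tree there is a finite level that decides, for all irreducible post-critically infinite quadratic polynomials at once, whether the Galois image can be conjugated into $H$. As a second application, the density of the primes modulo which $f^n$ is irreducible tends to zero uniformly over all such $f$. The results are unconditional.
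\end{abstract}

\maketitle

\section{Introduction}

Capelli's theorem on binomials shows that if $x^4-a$ is irreducible over $\Q$, then so is $x^{2^n}-a$ for every $n$. Up to a translation these binomials are the iterates of $(x+a)^2-a$, and one may ask whether the iterates $f^n$ of an arbitrary quadratic polynomial behave with similar uniformity. New factors can appear later than they do for binomials. The first two iterates of $f(x)=x^2-x-1$ are irreducible, while
$$f^3(x)=(x^4-3x^3+4x-1)(x^4-x^3-3x^2+x+1),$$
and infinitely many such examples are given in \cite{Illig}. In this paper we prove that for irreducible polynomials with integer coefficients, new factors stop appearing at a level independent of $f$.

\begin{theorem}\label{uniform}
There is an absolute constant $N$ with the following property. If $f\in\Z[x]$ is quadratic and irreducible over $\Q$, and $g$ is an irreducible factor of $f^N$, then $g\circ f^k$ is irreducible over $\Q$ for all $k\geq 0$. In particular, every iterate of $f$ has at most $2^N$ irreducible factors.
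\end{theorem}

The polynomial $f$ need not be monic. Some hypothesis like irreducibility is needed: for $a=2^{2^k}$, the $k$th iterate of $(x+a)^2-a$ has $k+1$ factors. Corollary \ref{reducible} gives a bound for reducible $f$ in terms of the rational preimages of $0$.

A polynomial whose iterates have boundedly many factors is called \emph{eventually stable}. Hamblen, Jones and Madhu \cite{HJM} and Jones and Levy \cite{JL} prove eventual stability under conditions on the reduction at one prime. The latter work covers monic quadratics with even middle coefficient, with a bound that depends on $f$. Tucker and Zhu \cite{TZ} have recently shown that the general conjecture of \cite{JL} fails for a power map of degree six. DeMark, Hindes, Jones, Misplon, Stoll and Stoneman \cite{DeMark} conjecture a uniform bound for the family $x^2+1/c$ and ask for uniform bounds in wider families. Theorem \ref{uniform} gives such a bound for the irreducible quadratics over $\Z$.

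The main ingredient is a statement about Galois groups. Let $f$ be an irreducible quadratic over a number field. The iterated preimages of $0$ form a binary rooted tree $T$, and the Galois action on them gives a closed subgroup $G_f$ of $\Aut(T)$. Jones \cite[Theorem 1.2]{Jones} constructed, for each $n\geq2$, a quadratic $f\in\Z[x]$ for which $G_f$ is transitive on all levels and contains a full cycle on level $n-1$, but none on level $n$. He drew a contrast with $\ell$-adic representations, where a large image can be recognized at a fixed finite level. We show that upper bounds on $G_f$ can always be recognized at a fixed finite level. Recall that $f$ is \emph{post-critically infinite} if its critical point has infinite forward orbit.

\begin{theorem}\label{rigid}
Let $\calO_S$ be a ring of $S$-integers in a number field $F$, and let $H$ be a closed subgroup of $\Aut(T)$. There is an $n=n(F,S,H)$ with the following property. Let $f\in\calO_S[x]$ be quadratic, irreducible over $F$, and post-critically infinite. If the action of $G_f$ on the first $n$ levels of $T$ is conjugate to a subgroup of the action of $H$, then $G_f$ is conjugate to a subgroup of $H$.
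\end{theorem}

The theorem has content when $H$ has infinite index. It is conjectured that $G_f$ always has finite index (see \cite{survey}). That conjecture remains open, and it concerns one $f$ at a time. Theorem \ref{rigid} allows one to pass from facts about individual polynomials to statements uniform in $f$. Theorem \ref{uniform} is one instance, and here is another.

\begin{corollary}\label{density}
Fix $F$, $S$ and $\epsilon>0$. There is an $n$ such that for every post-critically infinite quadratic $f\in\calO_S[x]$, the primes of $F$ modulo which $f^n$ is irreducible have density less than $\epsilon$.
\end{corollary}

Estimates for a fixed $f$, motivated by \cite[Conjecture 6.2]{Jones}, may be found in \cite{MOS, OST}. A different kind of finite-level criterion, for surjectivity in one-parameter families, is due to Hindes \cite{Hindes} under Vojta's conjecture, and to Stoll \cite{Stoll} for a positive proportion of the polynomials $x^2+c$.

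Our strategy is modeled on the uniform open image theorem of Cadoret and Tamagawa \cite{CT}, in which a subgroup of infinite index gives a tower of curves and one applies Faltings' theorem. Quadratic polynomials have two essential parameters, so here the tower consists of surfaces. We show that the integral points high in this tower are not Zariski dense. For one range of the parameters we use Runge's method (see \cite{Levin} for higher-dimensional versions). For the other we use the subspace theorem, in the manner of Corvaja and Zannier \cite{CZ}. The constants are ineffective, and the method does not reach polynomials with arbitrary rational coefficients.

Section \ref{setup} contains notation and a group-theoretic lemma. Section \ref{towers} treats the integral points. Theorem \ref{rigid} and Corollary \ref{density} are proved in Section \ref{numfields}. Section \ref{local} supplies two local results, and in Section \ref{factors} we combine these with Theorem \ref{rigid} to prove Theorem \ref{uniform}.

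\section{Setup and preliminary results}\label{setup}

We may enlarge $S$, and so we assume that it contains the archimedean places and the places above $2$. If $f(x)=b_2x^2+b_1x+b_0$, then $x\mapsto b_2x+b_1/2$ conjugates $f$ to $\phi(x)=x^2+c$ and sends $0$ to $a$, where
\begin{equation}\label{pair}
c=b_0b_2+b_1/2-b_1^2/4,\qquad a=b_1/2.
\end{equation}
We work with the pair $(c,a)$ and the polynomials $\phi^n(x)-a$. These are all separable unless $a=\phi^k(0)$ for some $k\geq1$. If $\phi-a$ is irreducible over the ground field, then $a$ has no rational preimage. In that case all $\phi^n-a$ are separable and $a$ is not periodic.

We take $T$ to be the tree of finite words $w$ in $\{0,1\}$. Level $n$ consists of the words of length $|w|=n$, and an \emph{end} is an infinite word. Put $W=\Aut(T)$. For $H\leq W$ let $H_n$ be the group induced on the first $n$ levels, and let $W(n)$ be the kernel of $W\to W_n$. A \emph{labeling} of $(c,a)$ is a family $(\beta_w)$ in an algebraic closure of the ground field with
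\begin{equation}\label{label}
\beta_\emptyset=a,\qquad \beta_{w0}^2=\beta_w-c,\qquad \beta_{w1}=-\beta_{w0}.
\end{equation}
We call the $\beta_w$ \emph{nodes}. In the separable case two labelings differ by an element of $W$, and a labeling identifies the Galois group with a closed subgroup $G(c,a)\leq W$.

Write $G\preceq H$ if $G$ is conjugate in $W$ to a subgroup of $H$, and likewise in $W_n$. For closed subgroups, compactness shows that $G\preceq H$ if and only if $G_n\preceq H_n$ for all $n$. A sequence of closed subgroups \emph{converges} to the closed subgroup $H$ if, for each $n$, its images in $W_n$ are eventually equal to $H_n$. Every sequence has a convergent subsequence.

An \emph{odometer} is an element $\omega\in W$ that acts as a $2^n$-cycle on each level $n$. For $t\leq n$, the orbits of $\omega^{2^t}$ on level $n$ are the sets of descendants of the vertices of level $t$. The following lemma is standard.

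\begin{lemma}\label{monodromy}
Let $k$ have characteristic zero, let $c\in k$, and let $\calG$ be the group of $(c,X)$ over $k(X)$. The inertia group at $X=\infty$ is topologically generated by an odometer. If $0$ has infinite orbit under $\phi$, then $\calG=W$.
\end{lemma}

\begin{proof}
The first assertion holds because $\phi^n$ is totally ramified at $\infty$. Suppose that $0$ has infinite orbit. At $X=\phi^n(0)$ the polynomial $\phi^{n-1}-X$ is separable, and the only multiple root of $\phi^n-X$ is a double root at $0$. Thus $\calG_n$ contains a transposition of two siblings of level $n$. Its conjugates generate the kernel of $W_n\to W_{n-1}$, and we conclude by induction.
\end{proof}

The next lemma says that the covers we shall consider are far from being totally ramified at $a=\infty$.

\begin{lemma}\label{group}
Let $H\leq W$ be closed, of infinite index, and transitive on level $1$. For a $2^n$-cycle $\omega\in W_n$, let $e(\omega)$ be the least $e>0$ with $\omega^e\in H_n$. Then $\max_\omega e(\omega)/[W_n:H_n]\to0$ as $n\to\infty$.
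\end{lemma}

\begin{proof}
The ratio in question is $|\langle\omega\rangle H_n|/|W_n|$. It is a power of $2$, and it does not decrease on projecting to a lower level. If the lemma fails, then by compactness there is an odometer $\omega$ for which these ratios are bounded below. They are then constant from some level $j\geq1$ on. Let $Z\cong\Z_2$ be the closure of $\langle\omega\rangle$, and let $x$ be the trivial coset in $W/H$. The constancy means that $Zx$ is open and stable under $W(j)$. Since $W/H$ has no isolated points, $Zx$ is infinite, and so $Z$ acts on it simply transitively.

Write $W(j)=\prod_{|v|=j}W^v$, where $W^v$ acts only on the descendants of $v$, and write $\omega^{2^j}=\prod_v\omega_v$ accordingly. Let $A$ be the closed abelian group generated by the $\omega_v$, and let $A_x$ be the stabilizer of $x$. Since $Ax\subseteq Zx$, the group $A/A_x$ contains $Z^{2^j}\cong\Z_2$ with finite index. Hence some $\omega_v$ has infinite order in $A/A_x$, and so topologically generates an open subgroup. The closure of $\langle\omega_v\rangle$ therefore acts simply transitively on a compact open set $Y\ni x$.

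Let $v'\neq v$ have level $j$. For large $k$ the group $U=W^{v'}\cap W(k)$ preserves $Y$. It commutes with $\omega_v$, so it acts on $Y\cong\Z_2$ by translations. But $U$ is topologically generated by involutions, so it acts trivially on $Y$. Thus $W^{v'}x$ is finite.

It follows that $v$ is the only vertex of level $j$ for which $W^vx$ is infinite. For $h\in H$ we have $W^{hv}x=hW^vx$, and so $H$ fixes $v$. This contradicts transitivity on level $1$.
\end{proof}

We shall use specialization in the following form. Let $\Gamma$ be an irreducible curve over $F$ in the $(c,a)$-plane. Suppose that $P\in\Gamma(F)$ is a smooth point at which $\phi-a$ is irreducible, and let $\calG\leq W$ be the group of the generic pair over $F(\Gamma)$. If $\Omega$ is a finite $W_n$-set, the orbits of $\calG$ on $\Omega$ correspond to finite covers of $\Gamma$, which we replace by their smooth projective models. These are unramified over $P$, and $G(P)$ is conjugate in $W$ to a decomposition group at $P$. Hence
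\begin{enumerate}
\item[($*$)] $G(P)$ fixes a point of $\Omega$ if and only if $P$ lifts to an $F$-rational point on one of these covers.
\end{enumerate}
A cover that has a rational point is geometrically irreducible.

Finally we recall the Diophantine tools; see \cite[Sections 7.2 and 7.3]{BG}. For each $v\in S$ fix an absolute value $|\cdot|_v$ on $\overline F$ that induces $v$ and extends a standard absolute value of $\Q$. Put
$$d_v=[F_v:\Q_v],\qquad \kappa=\sum_{v\in S}d_v,\qquad \|y\|=\max\bigl(1,\max_{v\in S}|y|_v\bigr).$$
For a vector, $\|\cdot\|$ is the maximum over the coordinates. Only finitely many $y\in\calO_S$ have $\|y\|$ below a given bound, and $\prod_{v\in S}|y|_v^{d_v}\geq1$ for nonzero $y\in\calO_S$.

\begin{theorem}[Siegel]\label{siegel}
Let $h$ be a nonconstant function on a smooth projective geometrically irreducible curve over $F$. If the genus is positive, or if $h$ has at least three distinct geometric poles, then only finitely many $F$-rational points have $h\in\calO_S$.
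\end{theorem}

\begin{theorem}[Schmidt, Schlickewei]\label{subspace}
For each $v\in S$ let $\ell_{1,v},\dots,\ell_{D,v}$ be independent linear forms in $D$ variables over $\overline F$, and let $\epsilon>0$. The $\mathbf x\in\calO_S^D$ with
$\prod_{v\in S}\prod_i|\ell_{i,v}(\mathbf x)|_v^{d_v}\leq\|\mathbf x\|^{-\epsilon}$
lie in finitely many proper subspaces of $F^D$.
\end{theorem}

\section{Integral points in towers}\label{towers}

In this section $H\leq W$ is closed, of infinite index, and transitive on level $1$. Call $(c,a)\in\calO_S^2$ \emph{admissible} if $\phi-a$ is irreducible over $F$ and $0$ has infinite orbit under $\phi$. Let $\Lambda_n$ be the set of admissible pairs with $G(c,a)_n\preceq H_n$. These sets decrease with $n$. Call a subset of $F^2$ \emph{degenerate} if it is not Zariski dense.

\begin{theorem}\label{degenerate}
The set $\Lambda_n$ is degenerate for large $n$.
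\end{theorem}

Let $R_n$ be the $F$-algebra with generators $C$ and $X_w$ for $|w|\leq n$, and relations $X_{w0}^2=X_w-C$ and $X_{w1}=-X_{w0}$. Put $X=X_\emptyset$. Then $R_n$ is free of rank $2^{2^n-1}=|W_n|$ over $R_0=F[C,X]$, and $W_n$ acts on it by permuting the $X_w$. Lemma \ref{monodromy} with $k=F(C)$ shows that $R_n$ is a domain, and that its fraction field is Galois over $F(C,X)$ with group $W_n$.

Put $r=[W_n:H_n]$, and choose $H_n$-invariant elements $u_1,\dots,u_r\in R_n$ that are linearly independent over $R_0$. We may take them to be polynomials over $\calO_S$ in $C$ and the $X_w$ with $|w|=n$.

Give each pair in $\Lambda_n$ a labeling $\beta$ for which $G(c,a)_n\leq H_n$. This defines a homomorphism $R_n\to\overline F$, $u\mapsto u(\beta)$. The numbers $u_i(\beta)$ are Galois-invariant and integral over $\calO_S$, so they lie in $\calO_S$. If $u\neq0$, then the pairs with $u(\beta)=0$ form a degenerate set, because the norm of $u$ to $R_0$ vanishes on them. Induction in \eqref{label} gives
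\begin{equation}\label{size}
|\beta_w|_v\leq2\max\bigl(\|a\|^{1/2^{|w|}},\|c\|^{1/2}\bigr)\qquad(v\in S).
\end{equation}

Theorem \ref{degenerate} follows at once from the next two lemmas. In their proofs we may discard finitely many pairs, and we may split the pairs into finitely many classes and treat each separately. Implied constants are independent of the pair.

\begin{lemma}\label{largea}
There are $n$ and $K\geq 1$ such that the pairs in $\Lambda_n$ with $\|a\|\geq\|c\|^K$ form a degenerate set.
\end{lemma}

\begin{proof}
By Lemma \ref{group}, we may choose $n$ so that $r\geq8(2\kappa+1)e(\omega)$ for every $2^n$-cycle $\omega\in W_n$. Let $M\geq1$ be an integer bounding the degrees of the $u_i$, and put
$$d=2^n,\qquad P=2dM,\qquad L=(2\kappa+1)P,\qquad K=4\kappa L.$$

First regard $s$ and $c$ as variables, and solve \eqref{label} up to level $n$ starting from $B_\emptyset=s^{-d}$. The binomial series gives, inductively,
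$$B_w=s^{-2^{n-|w|}}U_w(s,cs),$$
where $U_w$ is a power series in two variables over $\Q(\zeta)$, with $\zeta$ a primitive $d$th root of unity. These series converge near the origin at every place. For $|w|=n$ their constant terms are the $d$ distinct $d$th roots of unity. The substitution $s\mapsto\zeta s$ therefore permutes the $B_w$ by a $d$-cycle $\omega\in W_n$.

We may assume that $|a|_v=\|a\|$ for one fixed $v\in S$. Choose $s\in\overline F$ with $s^{-d}=a$. Since $K>d$, both $|s|_v$ and $|cs|_v$ tend to zero as $\|a\|\to\infty$. So the series converge at $v$, and their values form a labeling up to level $n$. After splitting into finitely many classes and relabeling the series, we may assume that the value of $B_w$ is $\beta_w$. Let $e=e(\omega)$ for the relabeled series. If $u$ is $H_n$-invariant, then $u(B)$ is unchanged by $s\mapsto\zeta^es$, so it involves only powers of $s^{d/e}$.

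Let $V$ be the $F$-vector space with basis $u_iX^jC^k$, where $0\leq j<M$ and $0\leq k<L$. Its dimension is $D=rML$. For $u\in V\otimes\overline F$ we can write
$$s^Pu(B)=\sum_{k<L}c^k\Psi_k(s,cs)=\sum_{l\geq0}p_l(c)s^l,$$
where the $\Psi_k$ are convergent power series. Here $\deg p_l<L+l$, and $p_l=0$ unless $d/e$ divides $l$. Requiring $p_l=0$ for all $l<L$ thus imposes at most
$$2L\cdot Le/d=4(2\kappa+1)eML\leq D/2$$
linear conditions on $u$.

Put $Q=\|a\|^{2M}\|c\|^{2L}$. By \eqref{size}, each $u\in V\otimes\overline F$ satisfies $|u(\beta)|\ll Q$ at every place of $S$. If $u$ meets the conditions above, then
$$|u(\beta)|_v\ll|s|_v^{L-P}\|c\|^{2L}=Q\,\|a\|^{-(4\kappa+2)M}.$$

Let $\mathbf x\in\calO_S^D$ be the vector of values of the given basis of $V$. At $v$, take the linear forms corresponding to a basis of $V\otimes\overline F$ in which at least half of the members meet the conditions. At the other places of $S$, take the coordinate forms. Then
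$$\prod_{v'\in S}\prod_i|\ell_{i,v'}(\mathbf x)|_{v'}^{d_{v'}}\ll Q^{\kappa D}\|a\|^{-(2\kappa+1)MD}=\|a\|^{-MD}\|c\|^{2\kappa LD}\leq\|a\|^{-D/2},$$
while $\|\mathbf x\|\ll\|a\|^{2M+1}$. By Theorem \ref{subspace}, each pair satisfies $u(\beta)=0$ for one of finitely many nonzero $u\in V$.
\end{proof}

\begin{lemma}\label{smalla}
For every $K\geq1$ there is an $n$ such that the pairs in $\Lambda_n$ with $\|a\|\leq\|c\|^K$ form a degenerate set.
\end{lemma}

\begin{proof}
Fix $j$ with $2^j\geq2K$. The ring $R'=R_j[s,s^{-1}]/(C+s^{-2})$ is free of finite rank over $F[s,s^{-1},X]$. Let $\mathbf y$ be the tuple of elements $y_w=s^2X_w$ with $|w|=j$. Multiplication by each $y_w$ is given by a fixed matrix over $F[s,s^{-1},X]$. Hence the monomials in $s,\mathbf y$ of degree less than $L$ span a subspace of $R'$ of dimension at most $\lambda L^2$, where $\lambda$ depends only on $j$.

Since $H$ has infinite index, we may choose $n>j$ with
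$$r>\lambda(\kappa+1)^2(4+2^{j+1})^2.$$
Let $M\geq1$ be an integer bounding the degrees of the $u_i$, and put $P=(4+2^{j+1})M$ and $L=(\kappa+1)P$.

We may assume that $|c|_v=\|c\|$ for one fixed $v\in S$. Choose $s\in\overline F$ with $s^{-2}=-c$. This gives a homomorphism $R'\to\overline F$, under which $y_w$ becomes $s^2\beta_w$. By \eqref{size} we have $|y_w|_v\leq2|s|_v=2\|c\|^{-1/2}$.

For $|w|=j$, the children of $\beta_w$ are $\pm s^{-1}\sqrt{1+y_w}$. The children of any node $s^{-1}U$ are $\pm s^{-1}\sqrt{1+sU}$. After splitting the pairs according to the signs, we therefore have
$$\beta_w=s^{-1}U_w(s,\mathbf y)\qquad(|w|=n)$$
at the place $v$, for fixed convergent power series $U_w$ with rational coefficients. Also $a=\phi^j(s^{-2}y_w)$ for $|w|=j$, so $s^{2^{j+1}}a$ is a fixed polynomial in $s$ and $\mathbf y$.

Let $V$ be the $F$-vector space with basis $u_iX^kC^l$, where $0\leq k,l<M$. Substituting these expansions in the basis gives an $F$-linear map $u\mapsto\Psi_u$ from $V$ to convergent power series over $F$, such that $u(\beta)=s^{-P}\Psi_u(s,\mathbf y)$. Send $u$ to the image in $R'$ of the part of $\Psi_u$ of degree less than $L$. Since $\dim V=rM^2>\lambda L^2$, some $u\neq0$ is sent to zero. We scale it to have coordinates in $\calO_S$, so that $u(\beta)\in\calO_S$.

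For this $u$ the terms of degree less than $L$ contribute nothing to the value, and so
$$|u(\beta)|_v\ll|s|_v^{L-P}=\|c\|^{-\kappa P/2}.$$
At the other places of $S$, \eqref{size} gives $|u(\beta)|\ll\|c\|^{(2+K)M}\leq\|c\|^{P/2}$. Thus $\prod_{v'\in S}|u(\beta)|_{v'}^{d_{v'}}\ll\|c\|^{-P/2}$, which forces $u(\beta)=0$ once $\|c\|$ is large. Only finitely many of our pairs have $\|c\|$ below a given bound.
\end{proof}

\section{Rigidity over number fields}\label{numfields}

\begin{proof}[Proof of Theorem \ref{rigid}]
If $H$ has finite index, take $n$ with $W(n)\leq H$. If $H$ fixes level $1$, take $n=1$; no irreducible $f$ then meets the hypothesis. Otherwise Section \ref{towers} applies. Put $\Lambda_\infty=\bigcap_n\Lambda_n$, the set of admissible pairs with $G(c,a)\preceq H$. We must show that $\Lambda_n=\Lambda_\infty$ for some $n$. Since the $\Lambda_n$ decrease, it is enough to show that some $\Lambda_n\setminus\Lambda_\infty$ is finite.

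By Theorem \ref{degenerate}, the Zariski closure of some $\Lambda_n$ is a finite union of points and curves. So it suffices to treat the smooth admissible points of one such curve $\Gamma$. Consider the covers of $\Gamma$ attached by ($*$) to $\Omega=W_n/H_n$. As $n$ varies they form a rooted tree, with finitely many vertices of each level. Call a cover \emph{rich} if infinitely many admissible points of $\Gamma$ lift to $F$-rational points on it.

We claim that rich covers have bounded degree over $\Gamma$. Suppose first that $c$ is constant on $\Gamma$. Then $0$ has infinite orbit, so $\calG=W$ by Lemma \ref{monodromy}, and there is one cover of each level. Its points above $a=\infty$ correspond to the orbits of an odometer on $W_n/H_n$. Each orbit has length $e(\omega)$ for some $2^n$-cycle $\omega$. By Lemma \ref{group} there are at least three orbits when $n$ is large, and then the cover is not rich, by Theorem \ref{siegel}.

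Suppose next that $c$ is not constant, and complete $\overline F(\Gamma)$ at a pole of $c$. As in \eqref{size}, we have $|\beta_w|\leq\max(|a|^{1/2^{|w|}},|c|^{1/2})$. So there is a $j$ with $|\beta_w|<|c|$ for all $|w|\geq j$. For these $w$, the element $1-\beta_w/c$ is a square in every finite extension of the completion that contains $\beta_w$. Hence all nodes lie in the extension generated by $\sqrt{-c}$ and the nodes of level $j$. If this extension has degree $e_0$, then in every cover the ramification indices above our pole are at most $e_0$. By Theorem \ref{siegel}, a rich cover has degree at most $2e_0$. This proves the claim.

Call a cover \emph{persistent} if it begins an infinite path of covers, all of degree one over it. A smooth admissible point that lifts to a rational point on a persistent cover lies in $\Lambda_\infty$. By the claim, every infinite path from the root contains a cover that is persistent or is not rich. By K\"onig's lemma there is an $n$ such that this always happens by level $n$. Thus every smooth point of $\Gamma$ in $\Lambda_n\setminus\Lambda_\infty$ lifts to one of finitely many covers that are not rich. There are only finitely many such points.
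\end{proof}

\begin{remark}
Neither hypothesis on $f$ can be removed. For the reducible pair $(1,\phi^n(3))$, the Galois group fixes a vertex of level $n$ but fixes no end. For the post-critically finite pair $(0,-3^{2^n})$, the action on the first $n$ levels is that of the abelian group $G(0,-1)$, but the full group is not abelian.
\end{remark}

\begin{proof}[Proof of Corollary \ref{density}]
We may assume that $f$ is irreducible. By Chebotarev's theorem, the density in question is the proportion of $2^n$-cycles in $(G_f)_n$, and this does not increase with $n$. If the corollary fails, there is a sequence of admissible pairs whose groups converge to some $H$, where every $H_n$ has a proportion at least $\epsilon$ of $2^n$-cycles.

Let $\sgn_k$ be the sign of the action on level $k$. A $2^n$-cycle has $\sgn_k=-1$ for $1\leq k\leq n$, so the image of $H$ under $(\sgn_k)_{k\geq1}$ has order at most $1/\epsilon$. By Theorem \ref{rigid}, some pair in the sequence has $G(c,a)\preceq H$. The discriminants of its polynomials $\phi^k-a$ then lie in finitely many square classes. Up to sign and squares, these discriminants are $\phi^k(0)-a$. So for some $\delta\in F^*$ the genus one curve $\delta y^2=\phi^2(x)-a$ has infinitely many rational points with $x=\phi^{k-2}(0)\in\calO_S$. This contradicts Theorem \ref{siegel}.
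\end{proof}

\section{Local results}\label{local}

To deduce Theorem \ref{uniform} we need to know that each individual $f$ is eventually stable, and that a long run of irreducible steps is never followed by a reducible one. We obtain both from reductions modulo primes. The factorization of iterates over finite fields is studied by Jones and Boston in \cite{JB}.

Identify level $n$ of $T$ with $\Z/2^n\Z$, and the set of ends with $\Z_2$. Call $\sigma\in W$ \emph{affine with multiplier $u$} if it is conjugate to a map $x\mapsto ux+b$.

\begin{lemma}\label{affine}
Let $\sigma$ be affine with multiplier $u\neq1$, where $u\equiv1\bmod4$. Then with at most one exception, every end has open orbit closure under $\sigma$. At each level $n>v_2(u-1)$, some vertex lies in the same orbit as its sibling.
\end{lemma}

\begin{proof}
We have $\sigma^k(x)-x=\frac{u^k-1}{u-1}\bigl((u-1)x+b\bigr)$, and the first factors are dense in $\Z_2$. So the orbit closure of $x$ is $x+((u-1)x+b)\Z_2$. For $x=0$ or $x=1$ this contains $x+(u-1)\Z_2$.
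\end{proof}

Let $p$ be odd, and let $E$ be a finite extension of $\Q_p$ with residue field of order $q$. Let $c,a\in E$ be integral, with all $\phi^n-a$ separable. Congruences are taken modulo the maximal ideal. If $c\equiv0$, call a node $\beta$ \emph{good} when $|\beta|>|c|$. If $c\equiv-2$, call it \emph{good} when $\beta\not\equiv\pm2$.

\begin{lemma}\label{tame}
Suppose that $c\equiv0$ or $c\equiv-2$.
\begin{enumerate}
\item If $a$ is good, then the group of $(c,a)$ over $E$ contains an affine element with multiplier $q^2$.
\item Of any two siblings, at least one has only good children.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $a$ is good and $c\equiv0$. Then every node is good, so a child $\beta'$ of $\beta$ satisfies $\beta'^2\in\beta U$, where $U$ is the group of principal units of $\overline E$. Squaring is bijective on $U$. Hence the nodes of level $n$ map bijectively, and Galois-equivariantly, to the $2^n$th roots of $a$ in $\overline E^*/U$. These form a coset of $\mu_{2^n}$. So a lift of the square of Frobenius is affine with multiplier $q^2$.

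Suppose that $a$ is good and $c\equiv-2$. Write the residue of $a$ as $z+z^{-1}$ with $z\in\mathbb F_{q^2}$ and $z\neq\pm1$. The nodes of level $n$ reduce to the distinct elements $y+y^{-1}$ with $y^{2^n}=z$. The square of Frobenius acts by $y\mapsto y^{q^2}$. This proves (1).

If $c=0$, then every node is good. Otherwise, a node $\beta$ with a child that is not good satisfies $|\beta-c|\leq|c|^2$ in the first case and $\beta\equiv2$ in the second. Neither condition can hold for both $\beta$ and $-\beta$. This proves (2).
\end{proof}

\begin{proposition}\label{open}
If $f\in\Z[x]$ is quadratic and irreducible over $\Q$, then every orbit of $G_f$ on the ends of $T$ is open.
\end{proposition}

\begin{proof}
Replacing $f$ by $b_2f(x/b_2)$, we may assume that $f$ is monic.

If $b_1$ is even, the result is contained in \cite{JL}, and we recall the argument. We have $f^2\equiv x^4\bmod2$. So every nonconstant monic factor of $f^{2k}$ has even constant term. Moreover $f^2(x)\equiv f^2(0)\bmod 2x$ for even $x$, which gives $v_2(f^{2k}(0))=v_2(f^2(0))<\infty$ for all $k\geq1$. This bounds the number of factors. So there are finitely many orbits, and each is open.

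If $b_1$ is odd, then $4c$ and $4c+8$ are odd integers by \eqref{pair}, and one of them has an odd prime factor $p$. Embed $\overline\Q$ in $\overline\Q_p$. By Lemma \ref{tame}(2), at most one end passes through no good node. By Lemmas \ref{tame}(1) and \ref{affine}, at most one end through a given good node has an orbit that is not open. Hence an orbit that is not open is countable, and therefore finite, since $G_f$ is profinite.

Along an end with finite orbit, the preimages of $0$ under the iterates of $f$ are algebraic integers of bounded degree. Their conjugates are bounded, by \eqref{size}. So two of them coincide, and $0$ is periodic. This is impossible because $f$ is irreducible.
\end{proof}

The last case of the next proof uses the identity by which the preimage trees of $x^2-1$ generate $2$-power roots of unity; see \cite{basilica}.

\begin{proposition}\label{gap}
For each $D$ there is an $N(D)\geq1$ with the following property. Let $[F:\Q]\leq D$, let $c\in\Z[1/2]$, and let $a\in F$ be integral over $\Z[1/2]$. If $\phi^{N(D)}-a$ is irreducible over $F$, then so is $\phi^n-a$ for every $n$.
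\end{proposition}

\begin{proof}
Suppose that $n\geq5$, that $\phi^{n-1}-a$ is irreducible, and that $\phi^n-a$ is not. We bound $n$ in terms of $D$. Comparing degrees, we see that every node $\beta$ of level $n$ satisfies
\begin{equation}\label{stall}
\beta\in F(\phi(\beta)).
\end{equation}
Embed $\overline F$ in $\overline\Q_3$. Let $E$ be generated over $\Q_3$ by $F$, $\sqrt{-1}$ and the nodes of level $2$. Its residue field $k$ has order $q\leq3^{16D}$. Modulo $3$, the number $c$ is congruent to one of $0$, $-2$, $-1$.

In the first two cases, Lemma \ref{tame} gives a good node of level $2$, and a Galois element that acts on the tree above it affinely with multiplier $q^2$. By \eqref{stall}, no node of level $n$ is conjugate to its sibling. So Lemma \ref{affine} gives $n-2\leq v_2(q^2-1)$.

Suppose that $c\equiv-1$. The two nodes of level $1$ cannot both be congruent to $-1$, so some pair of siblings of level $2$ has nonzero residues. One of these residues, say $a'$, differs from $-1$. Then $a'$ is not in the critical orbit $\{0,-1\}$, and the tree of $(-1,a')$ over $k$ has distinct nonzero nodes at each level. For this tree, consider the statement
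\begin{enumerate}
\item[$P(l,i)$:] $y+1$ is a $2^i$th power in $k(y)$ for every node $y$ of level $l$.
\end{enumerate}
By \eqref{stall} and Hensel's lemma, $P(n-3,1)$ holds.

Assume $P(l,i)$ with $l\geq2$ and $i\geq1$. Let $y'$ have level $l-1$, with children $\pm y$ and parent $y''$. Then
$$(1+y)(1-y)=-y'.$$
The left side is either a product of two $2^i$th powers in $k(y')$ or the norm of a $2^i$th power. So $-y'$ is a $2^i$th power in $k(y')$. The same argument for the sibling shows that $y'$ is one too, and hence so is $-1$.

If $y'\notin k(y'')$, then its norm $-(y''+1)$ is a square in $k(y'')$. Since $\sqrt{-1}\in k$, this gives $y'\in k(y'')$ after all. Thus $y''+1=y'^2$ is a $2^{i+1}$th power in $k(y'')$, and $P(l-2,i+1)$ holds.

We repeat this step until we have applied it with $l\in\{2,3\}$. It shows that $-1$ is a $2^i$th power in $\mathbb F_{q^4}$ for $i=\lfloor(n-3)/2\rfloor$. Therefore $\lfloor(n-3)/2\rfloor<v_2(q^4-1)$.
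\end{proof}

\section{The number of irreducible factors}\label{factors}

\begin{proof}[Proof of Theorem \ref{uniform}]
Say that an end with nodes $\beta^{(0)},\beta^{(1)},\dots$ \emph{stalls} at level $n$ if $\Q(\beta^{(n)})=\Q(\beta^{(n-1)})$. At all other levels the degree doubles. We must bound the levels at which stalls occur, independently of $f$ and of the end.

Suppose that there is no bound. Then there are irreducible $f_i\in\Z[x]$, with pairs $(c_i,a_i)$ and labelings, such that the end $\xi=000\cdots$ stalls at some level greater than $i$. Passing to a subsequence, we may assume that the groups $G(c_i,a_i)$ converge to a group $H$, which is transitive on level $1$.

Fix $m$, and let $i\geq m$. Proposition \ref{gap}, applied over $\Q(\beta^{(m)})$, shows that for $f_i$ the end $\xi$ stalls at some level in $(m,m+N(2^m)]$. Let $O_n$ be the $H$-orbit of the vertex of $\xi$ at level $n$. For large $i$ its size is $[\Q(\beta^{(n)}):\Q]$. So $|O_n|=|O_{n-1}|$ for infinitely many $n$, and
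\begin{equation}\label{thin}
|O_n|/2^n\longrightarrow0.
\end{equation}
Thus $H\xi$ has empty interior. By Proposition \ref{open}, no $i$ has $G(c_i,a_i)\preceq H$. In particular no pair occurs infinitely often. By Theorem \ref{rigid}, all but finitely many $f_i$ are post-critically finite. The only rational $c$ for which $0$ has finite orbit are $0$, $-2$ and $-1$. We may therefore assume that all $c_i$ equal one of these values.

Suppose that $c_i=0$ or $c_i=-2$. The nodes of level $n$ are the $2^n$th roots of $a_i$ in the first case. In the second they are the numbers $y+y^{-1}$ with $y^{2^n}=z$, where $a_i=z+z^{-1}$. Take an automorphism of $\overline\Q$ that raises all $2$-power roots of unity to the fifth power. Its square acts on the tree as an affine element with multiplier $25$. Such elements form a compact subset of $W$, so $H$ contains one. The orbit $H\xi$ has at least two points, so by Lemma \ref{affine} it has nonempty interior. This is a contradiction.

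Suppose finally that $c_i=-1$. By \eqref{thin} we may fix $n$ with $|O_n|\leq2^n/8$. Call the descendants at level $n$ of the vertices $0$ and $1$ the left and right halves. Let $\Omega$ be the set of $W_n$-translates of $O_n$. For each member of $\Omega$, some element of $W_n$ carries its left part to its right part. So each part has at most $2^{n-1}/8$ elements. Let $\calG$ be the group of $(-1,X)$ over $\Q(X)$, and let $\omega$ generate inertia at $\infty$. Each $G(-1,a_i)$ fixes a point of $\Omega$ when $i$ is large. By ($*$) and Theorem \ref{siegel}, we have a contradiction if every $\calG$-orbit on $\Omega$ contains at least three $\omega$-orbits.

Let $\pm y$ be the nodes of level $1$, with $y$ on the left. Let $L$ be the splitting field of $\phi^{n-1}(x)-y$ over $\overline\Q(y)$, and let $J\leq\calG_n$ be the image of the absolute Galois group of $L$. Then $J$ fixes the left half pointwise and is normalized by $\omega^2$. Its orbits on the right half are thus blocks for $\omega^2$. So they are the sets of descendants of the vertices of some level $t\geq1$. If $t\geq2$, then $L$ contains $\sqrt{1-y}$. This is impossible, because $L$ ramifies only over $y=0,-1,\infty$. Hence $J$ is transitive on the right half. It follows that every $\calG$-orbit on $\Omega$ contains at least eight sets with the same left part.

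No two of these sets differ by an even power of $\omega$. Indeed, such a power generates $\langle\omega^{2^t}\rangle$ for some $1\leq t\leq n$. If it preserves the left part, then that part is a union of full sets of descendants of vertices of level $t$. The same is then true of the right part, which is therefore preserved as well. So the eight sets lie in at least four $\omega$-orbits, and the proof is complete.
\end{proof}

\begin{corollary}\label{reducible}
Let $f\in\Z[x]$ be quadratic, and suppose that $0$ is not periodic. Let $\rho$ be the number of $y\in\Q$ with $f^k(y)=0$ for some $k\geq0$. Then every iterate of $f$ has at most $2^N\rho$ distinct irreducible factors over $\Q$, with $N$ as in Theorem \ref{uniform}.
\end{corollary}

\begin{proof}
We may assume that $f$ is monic, so that each such $y$ is an integer. Given a root $\beta$ of $f^n$, let $i$ be least with $y=f^i(\beta)\in\Q$. Since $0$ is not periodic, $y$ and $n$ determine $i$. If $i=0$, the corresponding factor is $x-y$. Otherwise $g(x)=f(x+y)-y$ is an irreducible quadratic in $\Z[x]$, and $\beta-y$ is a root of $g^i$. So each $y$ accounts for at most $2^N$ factors.
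\end{proof}

\end{document}
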